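\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts,latexsym}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1} }{\hfill$\Box$\bigskip}
\newcommand{\oG}{\overline{\Gamma}}

\begin{document}

\title{Saturation by disjoint cliques: the density and spectral Hajnal--Szemer\'{e}di theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $r\geq3$ be fixed, let $1\leq k\leq n/r$, and let $G$ be a graph of order $n$ without $k$ vertex-disjoint $r$-cliques. We determine the maximum spectral radius of $G$ up to $o(n)$, and the maximum number of edges of $G$ up to $o(n^{2})$, for all $r$ and $k$. The edge problem goes back to Erd\H{o}s (1962), and over the full range of $k$ it had been solved only for $r\leq4$.

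For fractional tilings both bounds hold without error terms. Above either bound, the cliques can be replaced by complete $r$-partite graphs with parts of logarithmic size.
\end{abstract}

\section{Introduction}

Write $\mu(G)$ for the spectral radius of a graph $G$, $e(G)$ for its number of edges, and $T_{r}(n)$ for the Tur\'{a}n graph with $r$ parts and $n$ vertices. Each of the conditions $e(G)>e(T_{r-1}(n))$ and $\mu(G)>\mu(T_{r-1}(n))$ forces a $K_{r}$ in a graph $G$ of order $n$. Nikiforov \cite{Nik09} showed that the spectral condition, like the edge condition, forces much more: for instance, many cliques on one edge, and a complete multipartite graph of logarithmic size with an extra edge.

These structures are local. The basic global question is how many \emph{vertex-disjoint} copies of $K_{r}$ a given value of $e(G)$ or $\mu(G)$ forces. The corresponding question for the minimum degree is answered by the Hajnal--Szemer\'{e}di theorem \cite{HaSz70}.

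For $r=2$, the edge problem was solved by Erd\H{o}s and Gallai \cite{ErGa59} and the spectral problem by Feng, Yu and Zhang \cite{FYZ07}. The edge problem for triangles was taken up by Erd\H{o}s \cite{Erd62} in 1962. When the number of cliques is small compared with $n$, the answer for every $r$ is due to Moon \cite{Moo68} and Simonovits \cite{Sim68} for edges, and to Ni, Wang and Kang \cite{NWK23} for the spectral radius. Allen, B\"{o}ttcher, Hladk\'{y} and Piguet \cite{ABHP15} solved the edge problem for triangles over the full range, for large $n$, and asked for its extension to larger cliques. Hou, Hu, Li, Liu, Yang and Zhang \cite{HHL25} solved the case $r=4$ asymptotically and proposed $r+1$ candidate extremal families in general.

We solve both problems asymptotically for every $r$. For $r\geq3$ and $0\leq\alpha\leq1/r$, set
\[
\sigma=\frac{1}{r-1},\qquad y=1-r\alpha,\qquad s_{l}=y+l\alpha=1-(r-l)\alpha .
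\]
Let $\bar{y}=\min(y,\sigma)$, and define
\[
h_{r}(\alpha)=\min\left\{ \min_{1\leq l\leq r-1}\frac{s_{l}^{2}}{l},\ \ \sigma-\min(2\alpha,\sigma)^{2},\ \ 2\bar{y}-(r-1)\bar{y}^{2}\right\} .
\]

\begin{theorem}
\label{thE}Let $r\geq3$ and $1\leq k\leq n/r$. The maximum number of edges of a graph of order $n$ without $k$ vertex-disjoint $r$-cliques is
\[
\left(1-h_{r}(k/n)+o(1)\right)n^{2}/2,
\]
where $o(1)\to0$ as $n\to\infty$, uniformly in $k$.
\end{theorem}

For the spectral problem, let $\mu_{0}(\alpha)=r\alpha$, and for $1\leq l\leq r-1$ let $\mu_{l}(\alpha)$ be the largest root $\mu$ of the equation
\begin{equation}
(1-\mu)(l\mu+s_{l})=s_{l}^{2}. \label{root}
\end{equation}
Define $M_{r}(\alpha)=\max_{0\leq l\leq r-1}\mu_{l}(\alpha)$.

\begin{theorem}
\label{thS}Let $r\geq3$ and $1\leq k\leq n/r$. The maximum spectral radius of a graph of order $n$ without $k$ vertex-disjoint $r$-cliques is
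\[
\left(M_{r}(k/n)+o(1)\right)n,
\]
where $o(1)\to0$ as $n\to\infty$, uniformly in $k$.
\end{theorem}

The upper bounds in both theorems follow from a saturation result. Write $K_{r}(t)$ for the complete $r$-partite graph with parts of size $t$.

\begin{theorem}
\label{thB}For $r\geq3$ and $\eta>0$ there are $c>0$ and $n_{0}$ with the following property. Let $0\leq\alpha\leq1/r$, and let $G$ be a graph of order $n>n_{0}$ such that
\[
\mu(G)>(M_{r}(\alpha)+\eta)n\qquad\text{or}\qquad2e(G)>(1-h_{r}(\alpha)+\eta)n^{2}.
\]
Then $G$ contains vertex-disjoint copies of $K_{r}(\lfloor c\ln n\rfloor)$ covering more than $r\alpha n$ vertices.
\end{theorem}

In particular, under the hypothesis studied in \cite{Nik09} we get the following.

\begin{corollary}
\label{cor}Let $r\geq3$, $\eta>0$, and
\[
c_{r}=\frac{2(r-1)}{2r-1+\sqrt{1+4(r-1)^{2}}}.
\]
There is $c>0$ such that every graph $G$ of large order $n$ with $\mu(G)>\mu(T_{r}(n))$ contains vertex-disjoint copies of $K_{r}(\lfloor c\ln n\rfloor)$ covering at least $(c_{r}-\eta)n$ vertices. The constant $c_{r}$ cannot be increased, even for copies of $K_{r}$.
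\end{corollary}

Behind these results are two exact inequalities. A \emph{weighted graph} $(G,m)$ is a graph whose vertices have masses $m_{u}\geq0$ with sum $1$. Let
\[
h(G,m)=1-2\sum_{uv\in E(G)}m_{u}m_{v},
\]
and let $\mu(G,m)$ be the largest eigenvalue of the matrix $[a_{uv}\sqrt{m_{u}m_{v}}]$, where $[a_{uv}]$ is the adjacency matrix of $G$. A \emph{fractional tiling} assigns numbers $f(T)\geq0$ to the $r$-cliques $T$ so that $\sum_{T\ni u}f(T)\leq m_{u}$ for every vertex $u$. Let $\nu(G,m)$ be the maximum of $\sum_{T}f(T)$.

\begin{theorem}
\label{thWE}If $r\geq3$ and $\nu(G,m)=\alpha$, then $h(G,m)\geq h_{r}(\alpha)$.
\end{theorem}

\begin{theorem}
\label{thWS}If $r\geq3$ and $\nu(G,m)=\alpha$, then $\mu(G,m)\leq M_{r}(\alpha)$.
\end{theorem}

\subsubsection*{Remarks}

\begin{itemize}
\item[-] The terms $s_{l}^{2}/l$ and $\mu_{l}$ come from the join of a clique and an $l$-partite Tur\'{a}n graph, and $\mu_{0}$ comes from a clique with isolated vertices. The last two terms of $h_{r}$ come from two further graphs, which are not needed for the spectral radius. All these graphs are described in Section \ref{pf}.

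\item[-] Thus $r+1$ families suffice for edges, the number predicted in \cite{HHL25}. For $r=3,4$ they are those of \cite{ABHP15,HHL25}. The new content of Theorem \ref{thE} is the upper bound.

\item[-] Linear programming duality is a familiar tool for tilings; see, e.g., \cite{HHP21}. Moving mass between nonadjacent vertices goes back to Motzkin and Straus \cite{MoSt65}; for a variant with several constraints see \cite{FuMa17}. Our proofs rest on the fact that, in an extremal graph, the degrees (or the squares of the eigenvector entries) are an affine function of an optimal fractional cover. One well-chosen clique then controls the whole graph.
\end{itemize}

Section \ref{pr} collects the tools and proves the lemma common to both problems. The theorems are proved in Section \ref{pf}.

\section{\label{pr}Preliminary results}

Throughout, $r\geq3$ is fixed. For a graph $G$ with vertex set $V$ we use:\medskip

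- $\Gamma(u)$ for the set of neighbors of $u$;

- $\oG(u)$ for $V\setminus\Gamma(u)$, so that $u\in\oG(u)$;

- $z(U)$ for $\sum_{u\in U}z_{u}$, where $z$ is a vector indexed by $V$;

- $H(z)$ for the quadratic form $\sum_{u}\sum_{v\in\oG(u)}z_{u}z_{v}$, so that $h(G,m)=H(m)$.\medskip

A \emph{cover} is a vector $w\geq0$ with $w(T)\geq1$ for every $r$-clique $T$.

\begin{fact}[\cite{MoSt65}]
\label{MS}If $q\geq1$, $G$ has no $K_{q+1}$, and $z\geq0$, then $H(z)\geq z(V)^{2}/q$.\hfill$\square$
\end{fact}

\begin{fact}[Duality]
\label{LP}The minimum of $\sum_{u}m_{u}w_{u}$ over all covers $w$ equals $\nu(G,m)$. If $w$ and $f$ are optimal, then $w(T)=1$ whenever $f(T)>0$, and $\sum_{T\ni u}f(T)=m_{u}$ whenever $w_{u}>0$.\hfill$\square$
\end{fact}

The next fact is the usual consequence of the regularity and counting lemmas. It is obtained by deleting the edges inside classes, in irregular pairs and in sparse pairs.

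\begin{fact}[see \cite{KoSi96}]
\label{reg}For $\gamma>0$ there are $N$ and $\xi>0$ such that every graph $G$ of large order $n$ has a spanning subgraph $G'$, with $e(G')\geq e(G)-\gamma n^{2}$, and a partition into at most $N$ classes, each independent in $G'$, with the following property. If classes $V_{1},\ldots,V_{r}$ span an $r$-clique of $G'$, then any sets $U_{i}\subseteq V_{i}$ with $|U_{i}|\geq\gamma|V_{i}|$ span at least $\xi n^{r}$ $r$-cliques of $G'$.\hfill$\square$
\end{fact}

\begin{fact}[\cite{Nik08}]
\label{blow}For fixed $\xi>0$ and large $n$, a graph of order $n$ with at least $\xi n^{r}$ $r$-cliques contains $K_{r}(\lfloor\xi^{r}\ln n\rfloor)$.\hfill$\square$
\end{fact}

The function $h_{r}$ is continuous and nonincreasing. For $l\geq1$ and $\mu>0$, the quadratic equation (\ref{root}) shows that
\begin{equation}
\mu>\mu_{l}(\alpha)\quad\Longleftrightarrow\quad1-\mu<\frac{s_{l}^{2}}{l\mu+s_{l}}. \label{crit}
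\end{equation}
The last fraction increases with $s_{l}$. Hence $M_{r}$ is continuous and nondecreasing, and $M_{r}(\alpha)\geq\mu_{r-1}(0)=1-\sigma\geq1/2$.

\subsubsection*{Minimal counterexamples}

Suppose that Theorem \ref{thWE} or Theorem \ref{thWS} fails, and take a counterexample $(G,m^{0})$ with the fewest vertices. Among all $m$ with $\nu(G,m)\leq\nu(G,m^{0})$, choose one that minimizes $h(G,m)$, or maximizes $\mu(G,m)$, respectively. This is possible, since $\nu(G,\cdot)$ is continuous. By monotonicity of $h_{r}$ and $M_{r}$, the pair $(G,m)$ is still a counterexample. All masses are positive, since vertices of mass zero can be deleted.

Let $\alpha=\nu(G,m)$. If $\alpha=0$, then $G$ has no $K_{r}$. Fact \ref{MS} then gives $h(G,m)\geq\sigma$ and, with the Cauchy--Schwarz inequality, $\mu(G,m)\leq1-\sigma$. Also $h_{r}(0)\leq\sigma$, $h_{r}(1/r)=0$ and $M_{r}(1/r)=1$. So $0<\alpha<1/r$, and $y>0$.

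Fix an optimal cover $w$ and an optimal fractional tiling $f$. Every point $m'$ of the polytope
\[
\Pi=\Big\{m'\geq0:\ m'(V)=1,\ \sum\nolimits_{u}m'_{u}w_{u}\leq\alpha\Big\}
\]
satisfies $\nu(G,m')\leq\alpha$. Therefore:

\begin{quote}
$(\ast)$ $m$ is optimal in $\Pi$, and no optimal point of $\Pi$ has a zero coordinate.
\end{quote}

Let $Z=\{p:w_{p}=0\}$. For $p\in Z$, let
\[
y_{p}=m_{p}-\sum_{T\ni p}f(T),\qquad\theta_{p}=\sum_{T\not\ni p}f(T).
\]
Then $y_{p}\geq0$ and $0\leq\theta_{p}\leq\alpha$. By Fact \ref{LP}, all uncovered mass lies in $Z$, so
\begin{equation}
m_{p}=y_{p}+\alpha-\theta_{p},\qquad\sum_{p\in Z}y_{p}=y. \label{mass}
\end{equation}
In particular, $Z\neq\varnothing$. Choose an $r$-clique $I$ with as many vertices in $Z$ as possible, and set
\[
i=|I\cap Z|,\qquad j=r-i,\qquad s=s_{i},\qquad P=Z\setminus I,\qquad\pi=m(P).
\]
If $i=0$, then no vertex of $Z$ lies in an $r$-clique, and so $m(Z)=y$.

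In both problems we shall find a vector $z$ and numbers $\rho>0$ and $\Delta$ for which the following holds, with $D_{u}=z(\oG(u))$.

\begin{quote}
$(\ast\ast)$ $Z$ is a clique, and $z(V)=1$. Every vertex $u$ satisfies $z_{u}\geq\rho m_{u}$ and $D_{u}\leq\Delta$, with equality in both when $u\in Z$.
\end{quote}

Given such $z$, define
\[
\kappa=\Delta/\rho,\qquad\delta=s-i\kappa,\qquad b_{p}=\kappa-\alpha-y_{p},\qquad B=\sum_{p\in I\cap Z}b_{p},\qquad R=\sum_{u\in I\setminus Z}D_{u}.
\]

\begin{lemma}
\label{key}Assume $(\ast\ast)$.

(a) If $p\in Z$, then $m(\oG(p)\setminus\{p\})\geq2\theta_{p}$ and $b_{p}\geq\theta_{p}$.

(b) We have $y\leq(r-1)(\kappa-\alpha)$, $\ \pi\geq B+\delta\geq\delta$, \ and $R\geq2\rho\pi$.

(c) We have $|P|\leq j-1$ and $\delta\leq|P|(\kappa-2\alpha)$.

(d) If $\delta>0$, then $\kappa>2\alpha$, $j\geq2$, and one of the following holds:

\quad(i) $j\geq3$ and $R\geq3\rho\pi$;

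\quad(ii) $(r-1)\Delta\geq1$ and $R\geq1-(i+1)\Delta+\rho\left(\pi+\dfrac{\pi}{j-1}\right)$.
\end{lemma}

\begin{proof}
Since $Z$ is a clique and $w(Z)=0$, we have $|Z|\leq r-1$, that is, $|P|\leq j-1$.

Let $p\in Z$, and let $T$ be an $r$-clique not containing $p$. If $p$ has at most one nonneighbor in $T$, then some vertex of $T\setminus Z$ can be replaced by $p$. This gives an $r$-clique of smaller weight, with more vertices in $Z$. Hence $p$ has at least two nonneighbors in $T\setminus Z$ whenever $f(T)>0$, and also when $T=I$.

The case $f(T)>0$ gives the first inequality of (a). By (\ref{mass}),
\[
\kappa\geq m(\oG(p))\geq m_{p}+2\theta_{p}=y_{p}+\alpha+\theta_{p},
\]
which gives the second. Summing $y_{p}\leq\kappa-\alpha$ over $Z$, we get the first inequality of (b). Next,
\[
B+\delta=\sum_{p\in P}y_{p}\leq\pi,
\]
and $B\geq0$. Let $c(v)$ be the number of $u\in I\setminus Z$ with $v\in\oG(u)$. Then $R=\sum_{v}c(v)z_{v}$, and the case $T=I$ shows that $c\geq2$ on $P$. This proves (b).

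No $r$-clique has more than $i$ vertices in $Z$. So $\sum_{p\in Z}(\alpha-\theta_{p})\leq i\alpha$, or $\sum_{p\in Z}\theta_{p}\geq|P|\alpha$. By (a), we get $y\leq(i+|P|)(\kappa-\alpha)-|P|\alpha$, which is (c).

If $\delta>0$, then (c) gives $P\neq\varnothing$, $\kappa>2\alpha$ and $j\geq2$. If $c\geq3$ on $P$, then (i) holds. Otherwise let $P_{2}=\{v\in P:c(v)=2\}$, and let $p\in P_{2}$ have the largest mass. Replace in $I$ the two nonneighbors of $p$ by $p$. We obtain an $(r-1)$-clique $J$ with $i+1$ vertices in $Z$. By the choice of $I$, it is a maximal clique. Thus the sets $\oG(u)$, $u\in J$, cover $V$, and $(r-1)\Delta\geq1$.

Let $W$ be the set of vertices adjacent to all of $J\cap Z$. Then $z(W)\geq1-(i+1)\Delta$, and $c\geq1$ on $W$ by the maximality of $J$. Also $P\setminus\{p\}\subseteq W$ and $p\notin W$. Hence
\[
R\geq z(W)+2z_{p}+\sum_{v\in P\setminus\{p\}}(c(v)-1)z_{v}\geq z(W)+\rho\big(\pi+m_{p}+m(P\setminus P_{2})\big).
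\]
Since $m_{p}+m(P\setminus P_{2})\geq\pi/|P|\geq\pi/(j-1)$, we obtain (ii).
\end{proof}

\section{\label{pf}Proofs}

We first prove the two weighted inequalities, keeping the notation of Section \ref{pr}, and then pass to ordinary graphs.

\subsubsection*{Proof of Theorem \ref{thWE}}

Let $(G,m)$ be a minimal counterexample, and write $h=H(m)$. We shall show that $h$ is at least one of the terms defining $h_{r}(\alpha)$, a contradiction.

Take $z=m$ and $\rho=1$. The gradient of $H$ at $m$ is $(2D_{u})$. By $(\ast)$ and the Lagrange conditions, there are $\Delta$ and $\beta\geq0$ with
\[
D_{u}=\Delta-\beta w_{u}\qquad\text{for all }u.
\]
If $p,p'\in Z$ are distinct and nonadjacent, then moving all the mass of $p'$ to $p$ keeps us in $\Pi$ and leaves $H$ unchanged, contrary to $(\ast)$. So $(\ast\ast)$ holds, with $\kappa=\Delta$.

We have $h=\sum_{u}m_{u}D_{u}=\Delta-\beta\alpha$. Also $i\Delta+R=r\Delta-\beta w(I)\leq r\Delta-\beta$. Eliminating $\beta$, we get
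\begin{equation}
h\geq\Delta s+\alpha R. \label{e1}
\end{equation}
If $\delta\leq0$, then $i\geq1$ and $h\geq\Delta s\geq s^{2}/i$, as required. So let $\delta>0$, and put
\[
\zeta=\Delta-2\alpha>0,\qquad E=y-i\alpha=\delta+i\zeta>0.
\]
Then (\ref{e1}) becomes
\begin{equation}
h\geq4\alpha y+\zeta E+\alpha(R-2\delta), \label{e2}
\end{equation}
where $R\geq2\delta$ by Lemma \ref{key}(b). We shall compare this with
\begin{equation}
s_{l}^{2}/l=4\alpha y+(y-l\alpha)^{2}/l. \label{e3}
\end{equation}

\emph{Case 1: $y\geq(r-1)\alpha$.} Lemma \ref{key}(b) gives $\zeta\geq(y-(r-1)\alpha)/(r-1)$, and clearly $E\geq y-(r-1)\alpha$. So $h\geq s_{r-1}^{2}/(r-1)$.\medskip

\emph{Case 2: $y<\alpha$.} Since $E>0$, we have $i=0$ and $m(Z)=y$. We claim that the sets $N_{p}=\oG(p)\setminus\{p\}$, $p\in Z$, form a chain. If not, take $q\in N_{p}\setminus N_{p'}$ and $q'\in N_{p'}\setminus N_{p}$. These vertices lie outside $Z$. With $\mathbf{e}_{u}$ denoting the unit vectors, let
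\[
\mathbf{d}=(\mathbf{e}_{q}-\mathbf{e}_{p})/w_{q}-(\mathbf{e}_{q'}-\mathbf{e}_{p'})/w_{q'}.
\]
This vector is orthogonal to the all-ones vector and to $w$, and hence to the gradient of $H$. Moreover, $H(\mathbf{d})$ equals $0$ if $q$ and $q'$ are adjacent, and $-2/(w_{q}w_{q'})$ otherwise. Moving along $\mathbf{d}$ until a mass vanishes contradicts $(\ast)$.

Choose $p\in Z$ with $N_{p}$ smallest. There are no edges between $N_{p}$ and $Z$. The set $\Gamma(p)$ has mass $1-\Delta$ and contains no $K_{r-1}$. By Fact \ref{MS},
\begin{align*}
h&\geq\frac{(1-\Delta)^{2}}{r-2}+m_{p}^{2}+2y(\Delta-m_{p})\\
&=\frac{(1-\Delta-(r-2)y)^{2}}{r-2}+(y-m_{p})^{2}+2y-(r-1)y^{2}.
\end{align*}
This suffices, as $y<\alpha<\sigma$.\medskip

\emph{Case 3: $\alpha\leq y<(r-1)\alpha$, and Lemma \ref{key}(d)(i) holds.} Now (\ref{e2}) gives $h-4\alpha y\geq\zeta E+\alpha\delta$. If $E<\alpha$, then $i\geq1$, and the right side is at least $E(\zeta+\delta)\geq E^{2}/i$. So $h\geq s_{i}^{2}/i$ by (\ref{e3}). If $E\geq\alpha$, the right side is at least
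\[
\alpha(\zeta+\delta)\geq\alpha E/(i+1)\geq\alpha^{2}/(i+1).
\]
Then $l=\lfloor y/\alpha\rfloor$ satisfies $i+1\leq l\leq r-1$, and $h\geq s_{l}^{2}/l$ by (\ref{e3}).\medskip

\emph{Case 4: $y\geq\alpha$, and Lemma \ref{key}(d)(ii) holds.} Now $\Delta\geq\sigma$, and (\ref{e1}) gives
\begin{equation}
h\geq\Delta(y-\alpha)+\alpha+\alpha\delta=\sigma(1-2\alpha)+(\Delta-\sigma)(y-\alpha)+\alpha\delta. \label{e4}
\end{equation}
If $2\alpha\geq\sigma$, then $h\geq\sigma(1-2\alpha)\geq(1-2\alpha)^{2}/(r-2)=s_{r-2}^{2}/(r-2)$.

Let $2\alpha<\sigma$. If $j\geq3$, then $y-\alpha>(r-3)\alpha\geq i\alpha$. So the last two terms of (\ref{e4}) add up to at least
\[
\alpha\big(i(\Delta-\sigma)+\delta\big)=\alpha\big((j-1)\sigma-j\alpha\big)\geq\alpha^{2},
\]
and $h\geq\sigma(1-\alpha)^{2}=s_{r-1}^{2}/(r-1)$. If $j=2$, then $s=1-2\alpha$ and $E=1-2(r-1)\alpha$, and
\[
h\geq\Delta s+2\alpha\delta=\Delta E+2\alpha s\geq\sigma E+2\alpha s=\sigma-4\alpha^{2}.
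\]
This completes the proof.\hfill$\Box$

\subsubsection*{Proof of Theorem \ref{thWS}}

Let $(G,m)$ be a minimal counterexample, and put
\[
\mu=\mu(G,m),\qquad\varepsilon=1-\mu,\qquad a=\alpha/\mu,\qquad L_{l}=l\mu+s_{l},\qquad g(l)=s_{l}^{2}/L_{l}.
\]
Since $\mu>M_{r}(\alpha)$, we have $\mu>1/2$ and $a<1/r$. By (\ref{crit}), and since $g(0)=y$,
\begin{equation}
\varepsilon<g(l)\qquad\text{for }l=0,1,\ldots,r-1. \label{contra}
\end{equation}
We shall contradict (\ref{contra}).\medskip

\emph{Step 1: the eigenvector.} Take $x\geq0$ with $\mu x_{u}=\sum_{v\in\Gamma(u)}m_{v}x_{v}$ for all $u$, scaled so that $z_{u}=m_{u}x_{u}$ satisfies $z(V)=1$. Then
\begin{equation}
\mu x_{u}=1-D_{u},\qquad\varepsilon=\sum_{u}m_{u}D_{u}. \label{eig}
\end{equation}
By $(\ast)$ and Rayleigh's principle, the function
\[
\Phi(m')=2\sum_{uv\in E(G)}m'_{u}m'_{v}x_{u}x_{v}-\mu\sum_{u}m'_{u}x_{u}^{2}
\]
is nonpositive on $\Pi$, and $\Phi(m)=0$. Its gradient at $m$ is $(\mu x_{u}^{2})$. So there are $\rho,\beta\geq0$ with
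\begin{equation}
x_{u}^{2}=\rho^{2}+\beta w_{u}\qquad\text{for all }u. \label{lag}
\end{equation}
Let $\Delta=1-\mu\rho$. If $\rho=0$, then (\ref{eig}) gives $\varepsilon\geq m(Z)\geq y$, contrary to (\ref{contra}). So $\rho>0$.

If $p,p'\in Z$ are distinct and nonadjacent, then moving all the mass of $p'$ to $p$ leaves $\Phi$ unchanged. It therefore does not decrease $\mu$, contrary to $(\ast)$. Thus $(\ast\ast)$ holds, and
\[
\rho=\frac{1}{\mu+\kappa},\qquad\Delta=\frac{\kappa}{\mu+\kappa}.
\]

\emph{Step 2: the analogue of (\ref{e1}).} We show that
\begin{equation}
\varepsilon\geq\Delta s+\alpha\left(1-\frac{\Delta}{2}\right)R-\frac{2}{3}\alpha\rho B. \label{s1}
\end{equation}
Let $F_{u}=2D_{u}-D_{u}^{2}=1-\mu^{2}x_{u}^{2}$ and $F=2\Delta-\Delta^{2}$. By (\ref{lag}), $F_{u}=F-\mu^{2}\beta w_{u}$. Using $w(I)\geq1$ as in (\ref{e1}), and then $D_{u}\leq\Delta$, we get
\[
\sum_{u}m_{u}F_{u}\geq yF+\alpha\sum_{u\in I}F_{u}\geq sF+\alpha(2-\Delta)R.
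\]
For $q\notin Z$, the number $D_{q}^{2}$ is at least the sum of $z_{p}^{2}$ over the nonneighbors $p\in I\cap Z$ of $q$. Also $m(Z)\geq s-\sum_{p\in I\cap Z}\theta_{p}$ by (\ref{mass}). So Lemma \ref{key}(a) gives
\[
\sum_{u}m_{u}D_{u}^{2}\geq\Delta^{2}s-\sum_{p\in I\cap Z}\theta_{p}(\Delta^{2}-2z_{p}^{2}).
\]
By (\ref{eig}), the left sides of the last two displays add up to $2\varepsilon$. Since $\theta_{p}\leq\alpha$, inequality (\ref{s1}) will follow from
\begin{equation}
\Delta^{2}/2-z_{p}^{2}\leq\tfrac{2}{3}\rho b_{p}\qquad(p\in Z). \label{loss}
\end{equation}
Note that $\Delta-z_{p}=\rho(b_{p}+\theta_{p})\leq2\rho b_{p}$. If $\Delta\leq5/9$, then
\[
\Delta^{2}/2-z_{p}^{2}\leq\tfrac{3}{5}\Delta(\Delta-z_{p})\leq\tfrac{2}{3}\rho b_{p},
\]
where the first inequality is $(z_{p}-3\Delta/10)^{2}+\Delta^{2}/100\geq0$. If $\Delta\geq5/9$, we use $\rho\theta_{p}\leq\rho\alpha=a(1-\Delta)\leq(1-\Delta)/3$. This gives $\rho b_{p}\geq\Delta-z_{p}-(1-\Delta)/3$, and so
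\[
\tfrac{2}{3}\rho b_{p}-\Delta^{2}/2+z_{p}^{2}\geq\left(z_{p}-\tfrac{1}{3}\right)^{2}+\frac{16\Delta-9\Delta^{2}-6}{18}.
\]
The last term is positive on $[5/9,1]$. This proves (\ref{loss}) and (\ref{s1}).\medskip

\emph{Step 3: we have $\delta>0$.} Write $L=L_{i}$. Suppose that $\delta\leq0$, so that $i\geq1$. By Lemma \ref{key}(b), $(1-\Delta/2)R\geq\rho\pi\geq\frac{2}{3}\rho(B+\delta)$. Hence (\ref{s1}) gives $\varepsilon\geq\Delta s-\frac{2}{3}\alpha\rho|\delta|$. On the other hand, $s\geq i\alpha$, and so
\[
\Delta s-g(i)=\rho|\delta|\frac{s\mu}{i\mu+s}\geq\rho|\delta|\frac{\alpha\mu}{\mu+\alpha}\geq\frac{3}{4}\alpha\rho|\delta|.
\]
Thus $\varepsilon\geq g(i)$, contrary to (\ref{contra}).\medskip

\emph{Step 4: a change of variables.} Define
\[
\Delta^{*}=\frac{2\alpha}{\mu+\alpha}=\frac{2a}{1+a}<\frac{1}{2},\qquad l^{*}=\frac{y(\mu-\alpha)}{\alpha(\mu+\alpha)},\qquad\varepsilon^{*}=\frac{4\alpha y\mu}{(\mu+\alpha)^{2}}.
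\]
Since $L_{l}=y+l(\mu+\alpha)$, we have $(\mu+\alpha)s_{l}=y\mu+\alpha L_{l}$ and $y\mu-\alpha L_{l}=\alpha(\mu+\alpha)(l^{*}-l)$. It follows that, for all real $l\geq0$,
\begin{equation}
\frac{s_{l}}{L_{l}}=\Delta^{*}+\frac{\alpha(l^{*}-l)}{L_{l}},\qquad g(l)=\varepsilon^{*}+\frac{\alpha^{2}(l^{*}-l)^{2}}{L_{l}}. \label{ids}
\end{equation}
Let $d=l^{*}-i$ and $\tau=L(\Delta-\Delta^{*})/\alpha$. Then
\begin{equation}
\rho\delta=\frac{s-\Delta L}{\mu}=a(d-\tau). \label{rd}
\end{equation}
In particular, $\tau<d$ and $\Delta<s/L$. Substituting $s=\Delta^{*}L+\alpha d$, and using $a(2-\Delta^{*})=\Delta^{*}$ and $\Delta^{*}(s+\alpha d)=\varepsilon^{*}$, we obtain the identity
\[
\Delta s+\alpha(2-\Delta)\rho\delta=\varepsilon^{*}+\frac{\alpha^{2}}{L}\tau\big(d-a(d-\tau)\big).
\]
If $i=0$, then $B=0$. If $i\geq1$, then $\Delta<s/(\mu+s)<2/3$. In both cases $(1-\Delta/2)B\geq2B/3$. So whenever $X$ satisfies
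\begin{equation}
R\geq\rho(B+2\delta+X), \label{X}
\end{equation}
inequality (\ref{s1}) yields
\begin{equation}
\varepsilon-\varepsilon^{*}\geq\frac{\alpha^{2}}{L}\tau\big(d-a(d-\tau)\big)+\alpha\left(1-\frac{\Delta}{2}\right)\rho X. \label{s2}
\end{equation}
By Lemma \ref{key}(b), we may always take $X=0$.\medskip

\emph{Step 5: we have $l^{*}<r-1$ and $\varepsilon<2\alpha$.} Suppose that $l^{*}\geq r-1$. Lemma \ref{key}(b) gives $\kappa\geq s_{r-1}/(r-1)$, that is, $\Delta\geq s_{r-1}/L_{r-1}$. By (\ref{ids}), $\tau/L\geq(l^{*}-r+1)/L_{r-1}\geq0$. By (\ref{rd}) and Lemma \ref{key}(c),
\[
d-a(d-\tau)=d-\rho\delta\geq d-(j-1)=l^{*}-r+1.
\]
Now (\ref{s2}) and (\ref{ids}) give $\varepsilon\geq g(r-1)$, a contradiction.

So $l^{*}<r-1$, and $s_{r-1}/L_{r-1}<\Delta^{*}$. Therefore $\varepsilon<g(r-1)<(1-\alpha)\Delta^{*}$. This rearranges to $(\varepsilon-2\alpha)(\mu-\alpha)<0$, and so $\varepsilon<2\alpha$.\medskip

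\emph{Step 6: we have $j\geq3$, and (\ref{X}) holds with $X=\min(\delta,2\alpha)$.} In case (i) of Lemma \ref{key}(d) this is immediate from $\pi\geq B+\delta$. In case (ii), note that
\[
1-(i+1)\Delta=\rho(\mu-i\kappa)=\rho(\delta+j\alpha-\varepsilon)>\rho\big(\delta+(j-2)\alpha\big).
\]
If $j=2$, the left side is $1-(r-1)\Delta\leq0$, which is impossible. So $j\geq3$, and
\[
\frac{R}{\rho}\geq B+2\delta+(j-2)\alpha+\frac{\delta}{j-1}.
\]
The sum of the last two terms is a convex combination of $(j-1)\alpha$ and $\delta$. This proves the claim.

From now on $X=\min(\delta,2\alpha)$. Three cases remain.\medskip

\emph{Case 1: $d\leq3/4$ and $i=0$.} Here $m(Z)=y$ and
\[
y=l^{*}\alpha\,\frac{1+a}{1-a}\leq\frac{3(r+1)}{4(r-1)}\,\alpha\leq\frac{r\alpha}{r-1}<\frac{\mu}{r-1}.
\]
Let $U=V\setminus Z$. Choose $p\in Z$ maximizing $\zeta=z(\Gamma(p)\cap U)$. We have $\mu\rho=z(\Gamma(p))\leq\zeta+\rho y$, and so $\zeta\geq(r-2)\rho y$. As $\Gamma(p)$ contains no $K_{r-1}$, Fact \ref{MS} gives
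\[
\mu\sum_{u\in U}m_{u}x_{u}^{2}=\sum_{u\in U}z_{u}z(\Gamma(u))\leq z(U)^{2}-\frac{\zeta^{2}}{r-2}+\rho y\zeta\leq z(U)^{2}.
\]
By the Cauchy--Schwarz inequality, $z(U)^{2}\leq(1-y)\sum_{u\in U}m_{u}x_{u}^{2}$. Hence $\varepsilon\geq y=g(0)$, a contradiction.\medskip

\emph{Case 2: $d\leq3/4$ and $i\geq1$.} Since $j\geq3$, we have $r\geq4$ and $a<1/4$. Thus $y<\frac{5}{3}(i+\frac{3}{4})\alpha$. Since $\kappa>2\alpha$, we get $\delta<y-i\alpha<2i\alpha$, and so $X\geq\delta/i$. By (\ref{ids}), (\ref{rd}) and (\ref{s2}),
\[
\varepsilon-g(i)\geq\frac{\alpha^{2}(d-\tau)}{L}\left(\frac{(1-\Delta/2)L}{i\mu}-(d+a\tau)\right).
\]
Here $(1-\Delta/2)L>L-s/2>i\mu$, while $d+a\tau<(1+a)d<1$. So $\varepsilon>g(i)$, a contradiction.\medskip

\emph{Case 3: $d>3/4$.} Let $l$ be an integer nearest to $l^{*}$. Then $i+1\leq l\leq r-1$, $|l-l^{*}|\leq\min(d/3,1/2)$, and $L_{l}\geq\max(L,\mu)$. By (\ref{contra}) and (\ref{ids}),
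\begin{equation}
\varepsilon-\varepsilon^{*}<\min\left(\frac{\alpha^{2}d^{2}}{9L},\ \frac{\alpha^{2}}{4\mu}\right). \label{s3}
\end{equation}
We show that (\ref{s2}) contradicts (\ref{s3}) for every value of $\tau<d$.

If $\tau\geq d/3$, the first term on the right of (\ref{s2}) is at least $\alpha^{2}\tau^{2}/L\geq\alpha^{2}d^{2}/(9L)$, and the second is nonnegative.

If $0\leq\tau<d/3$, the first term is nonnegative, and $\Delta<\Delta^{*}+(s/L-\Delta^{*})/3<2/3$. Moreover, $\rho\delta=a(d-\tau)\geq a/2$ and $2\alpha\rho=2a(1-\Delta)\geq2a/3$. So the second term is at least $\alpha\cdot\frac{2}{3}\cdot\frac{a}{2}=\alpha^{2}/(3\mu)$.

Finally, let $\tau<0$. Then $\Delta<\Delta^{*}$, that is, $\kappa<2\alpha\mu/(\mu-\alpha)$. By Lemma \ref{key}(c),
\[
\delta<(r-1)\frac{2\alpha^{2}}{\mu-\alpha}<2\alpha,
\]
so $X=\delta$. The second term of (\ref{s2}) is therefore at least $\frac{3}{4}\alpha ad$. Since $\kappa>2\alpha$, we have $\Delta>2a/(1+2a)$. So the first term is at least
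\[
-\alpha d(1-a)(\Delta^{*}-\Delta)\geq-\alpha d\,\frac{2a^{2}(1-a)}{(1+a)(1+2a)}\geq-\frac{1}{4}\alpha ad,
\]
where the last step is $10a^{2}-5a+1\geq0$. Altogether, $\varepsilon-\varepsilon^{*}\geq\frac{1}{2}\alpha ad>\alpha^{2}/(4\mu)$. This completes the proof.\hfill$\Box$

\subsubsection*{Proof of Theorem \ref{thB}}

Choose $\gamma>0$ so that $\sqrt{2\gamma}<\min(\eta/2,1)$, and so that $M_{r}$ and $h_{r}$ vary by less than $\eta/2$ on intervals of length $2\gamma$. Apply Fact \ref{reg}, and give each vertex of $G'$ mass $1/n$. Then
\[
h(G',m)=1-2e(G')/n^{2},\qquad\mu(G',m)=\mu(G')/n\geq\mu(G)/n-\sqrt{2\gamma},
\]
since a graph with at most $\gamma n^{2}$ edges has spectral radius at most $\sqrt{2\gamma}\,n$. By the hypothesis and Theorem \ref{thWE} or \ref{thWS}, the number $\nu=\nu(G',m)$ exceeds $\alpha+2\gamma$.

Take an optimal fractional tiling of $G'$. For a set $S$ of $r$ classes, let $f_{S}$ be the total value of the cliques spanned by $S$. For each class $U$ we have $n\sum_{S\ni U}f_{S}\leq|U|$. Put $c=\xi^{r}$ and $t=\lfloor c\ln n\rfloor$.

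For each $S$ in turn, select $\lfloor(1-\gamma)nf_{S}/t\rfloor$ copies of $K_{r}(t)$ in $G'$ within the classes of $S$, one at a time, each disjoint from all earlier copies. Such a copy has exactly $t$ vertices in each class of $S$, because the classes are independent. Hence at least $\gamma|U|$ vertices of every class $U$ are unused at every stage, and Facts \ref{reg} and \ref{blow} provide the next copy. For large $n$, the number of covered vertices is at least
\[
r\big((1-\gamma)\nu n-tN^{r}\big)>r\alpha n.
\]
This completes the proof.\hfill$\Box$

\subsubsection*{Proof of Theorems \ref{thE} and \ref{thS}}

A copy of $K_{r}(t)$ splits into $t$ disjoint $r$-cliques, so Theorem \ref{thB} with $\alpha=k/n$ gives both upper bounds. For the lower bounds, consider the following graphs of order $n$, where $\vee$ denotes the join. None of them has $k$ disjoint $r$-cliques.\medskip

(1) For $1\leq l\leq r-1$, take $K_{(r-l)k-1}\vee T_{l}(n-(r-l)k+1)$. Each $r$-clique uses at least $r-l$ vertices of the first factor. This graph has $(1-s_{l}^{2}/l+o(1))n^{2}/2$ edges. Its normalized quotient matrix tends to
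\[
\begin{pmatrix}1-s_{l}&s_{l}\\1-s_{l}&s_{l}-s_{l}/l\end{pmatrix},
\]
whose characteristic equation is (\ref{root}). So its spectral radius is $(\mu_{l}(\alpha)+o(1))n$.

(2) Take $K_{rk-1}$ together with isolated vertices. Its spectral radius is $(\mu_{0}(\alpha)+o(1))n$.

(3) If $2\alpha\leq\sigma$, place a $K_{2k-1}$ inside one part of $T_{r-1}(n)$. Each $r$-clique uses at least two of its vertices. This graph has $(1-\sigma+4\alpha^{2}+o(1))n^{2}/2$ edges.

(4) Let $q=n-rk+1$. If $(r-1)q\leq n$, take $T_{r-2}((r-2)q)\vee(K_{n-(r-1)q}\cup\overline{K_{q}})$. The $q$ vertices of $\overline{K_{q}}$ lie in no $r$-clique. This graph has $(1-2y+(r-1)y^{2}+o(1))n^{2}/2$ edges.\medskip

When (3) is not defined, the corresponding term of $h_{r}$ is $\sigma-\sigma^{2}\geq s_{r-2}^{2}/(r-2)$. When (4) is not defined, the corresponding term is $\sigma-o(1)\geq s_{r-1}^{2}/(r-1)-o(1)$. In these cases (1) suffices.\hfill$\Box$

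\subsubsection*{Proof of Corollary \ref{cor}}

By (\ref{crit}), and directly for $l=0$, the inequality $\mu_{l}(\alpha)<1-1/r$ holds exactly when $2rs_{l}>1+\sqrt{1+4l(r-1)}$. This is equivalent to
\[
r\alpha<\frac{2(r-1)}{2r-1+\sqrt{1+4l(r-1)}}.
\]
The right side is smallest for $l=r-1$, when it equals $c_{r}$. So $M_{r}(\alpha)<1-1/r$ whenever $r\alpha<c_{r}$. Since $\mu(T_{r}(n))=(1-1/r+o(1))n$, Theorem \ref{thB} gives the first assertion. If $r\alpha>c_{r}$, then (\ref{root}) gives $\mu_{r-1}(\alpha)>1-1/r$, and graph (1) with $l=r-1$ gives the second.\hfill$\Box$

\subsubsection*{Concluding remarks}

Theorems \ref{thWE} and \ref{thWS} are exact, but Theorems \ref{thE} and \ref{thS} are only asymptotic. For $k=o(n)$ they say nothing beyond the Erd\H{o}s--Stone theorem and its spectral version. We have not determined the exact extremal graphs for large $n$, as \cite{ABHP15} does for edges when $r=3$. A stability version of the two weighted inequalities would be the natural first step.

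\end{document}
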